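# Quasi-periodic vortices with Lipschitz vorticity for the planar Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct time-periodic and quasi-periodic classical solutions of the two-dimensional incompressible Euler equations made of interacting vortices. Each vortex has Lipschitz, compactly supported vorticity of one sign. Every non-degenerate KAM torus of the point vortex system is followed for all times by such a solution, with the same frequencies and for every small core size. In particular, we obtain classical solutions that leapfrog forever, and translating symmetric dipoles that oscillate with any number of frequencies. The non-rigid vortex motions previously constructed by KAM methods are patches. For continuous vorticity, the linearized equation has continuous spectrum and its critical layers are dense. We make the vorticity constant near every critical layer, and we distribute its gradient on the remaining set according to the boundary values of a bounded Herglotz function. This makes all the Rayleigh operators uniformly invertible, so that no Melnikov condition is needed.

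## 1 Introduction and main results

### 1.1 General overview and formal result

Let $\mathscr D\subset\mathbb C$ be the plane, the half-plane $\{\operatorname{Re}x>0\}$, or a smooth bounded simply connected domain. Let $G(x,y)=\frac1{2\pi}\log|x-y|+G_{\rm reg}(x,y)$ be its Green function. We study the Euler equations
$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\psi,\qquad \psi(x)=\int G(x,y)\,\omega(y)\,dy. \tag{1.1}$$
Concentrated vortices with circulations $\Gamma_n\ne0$ formally obey the point vortex system
$$\dot z_n=\mathcal F_n(z):=\sum_{m\ne n}\Gamma_m\nabla_x^\perp G(z_n,z_m)+\Gamma_n\nabla_x^\perp G_{\rm reg}(z_n,z_n),\qquad 1\le n\le N. \tag{1.2}$$
This system has many non-rigid recurrent motions, such as the leapfrogging orbits of Love [21] and the invariant tori of Khanin [17]. We show that non-degenerate motions of this kind are realized by exactly periodic or quasi-periodic *classical* solutions of (1.1).

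#### 1.1.1 Non-rigid motions of vortex patches

Berti, Hassainia and Masmoudi [3] found quasi-periodic patches near Kirchhoff ellipses. Hassainia, Hmidi and Masmoudi [15] desingularized a large Cantor set of leapfrogging orbits, and Hassainia, Hmidi and Roulley [16] treated one vortex in a bounded domain. Franzoi, Hmidi and Montalto [11] constructed periodic patches near translating dipoles, and asked for higher-dimensional tori near such dipoles. Their paper is the starting point of the present one. We refer to [12] for a survey.

In all these works the vorticity is discontinuous. The unknowns are finitely many curves, the linearized operator has discrete spectrum, and resonances are avoided by excluding parameters.

#### 1.1.2 Continuous vorticity

Rigidly rotating solutions with smooth vorticity were constructed in [6]. Smooth quasi-periodic solutions were obtained in [7, 10] by gluing compactly supported steady flows, which do not interact with each other. For interacting vortices, (1.2) has been justified on finite or long time intervals [9, 22, 23], and for all positive times for some configurations that separate [8]. To our knowledge, no periodic or quasi-periodic solution with continuous vorticity was known near a non-rigid motion of (1.2).

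#### 1.1.3 Critical layers

In a continuous monotone vortex, the angular velocities of the level curves fill an interval. A periodic or quasi-periodic strain therefore resonates with a dense set of level curves, whatever the parameters. Such critical layers are the source of inviscid damping [1].

Grad [14] met the same difficulty for toroidal plasma equilibria, and proposed to flatten the pressure at every resonance. See [5] for stepped profiles and [19] for a study of fractal ones. We borrow this idea. Flattening alone is not enough, since a plateau can turn a damped mode into a true eigenmode [4]. Infinitely many plateaus may thus create infinitely many new frequencies in each angular mode. Our main new ingredient is a profile for which this does not happen.

### 1.2 Main contributions

Let $\mathcal T$ be the space of translations preserving $\mathscr D$, acting diagonally on $\mathbb C^N$. Let $d\ge1$ and let $\varpi\in\mathbb R^d$ be Diophantine, that is, $|\varpi\cdot\ell|\gtrsim|\ell|^{-\tau}$ for some $\tau$ and all $\ell\in\mathbb Z^d\setminus\{0\}$. We write $\partial_\varpi=\varpi\cdot\partial_\varphi$.

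**Definition 1.1.** Let $p^0:\mathbb T^d\to\mathscr D^N$ be analytic and collision-free, and suppose that $p^0(\varpi t)+\mathtt U^0t$ solves (1.2) for some $\mathtt U^0\in\mathcal T$. Set $\mathcal L=\partial_\varpi-d\mathcal F(p^0)$. We call $p^0$ a *non-degenerate KAM torus* if the following hold.

- **(H1)** *Maximal dimension.* We have $d=N$ if $\mathscr D$ is bounded, $d=N-2$ if $\mathscr D=\mathbb C$ and $\sum\Gamma_n=0$, and $d=N-1$ otherwise. The vectors $\partial_{\varphi_i}p^0$, together with a basis of $\mathcal T$, are linearly independent at every $\varphi$.
- **(H2)** *Twist.* For every $v\in\mathbb R^d$ there are an analytic $q:\mathbb T^d\to\mathbb C^N$ and $\mathtt U'\in\mathcal T$ with $\mathcal Lq+(\partial_\varphi p^0)v+\mathtt U'=0$.

Condition (H2) is Kolmogorov's condition: to first order, the frequency vector can be moved in any direction.

**Theorem 1.1.** *There is a radial nonincreasing function $\bar\omega\in C^1(\mathbb C)$, supported in the closed unit disc, with the following property. Let $p^0$ be a non-degenerate KAM torus. For every sufficiently small $\varepsilon>0$, equation (1.1) has a solution*
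$$\omega(t,x)=\sum_{n=1}^N\omega_n(\varpi t,\,x-\mathtt U_\varepsilon t),\qquad t\in\mathbb R,\quad \mathtt U_\varepsilon\in\mathcal T,$$
*such that:*

*(i) $\omega_n$ is Lipschitz on $\mathbb T^d\times\mathscr D$, has the sign of $\Gamma_n$, and satisfies $\int\omega_n\,dx=\Gamma_n$;*

*(ii) $|\omega_n(\varphi,\cdot)|$ has a unique maximum point $p_n^\varepsilon(\varphi)$ and is supported within distance $C\varepsilon$ of it. The map $p^\varepsilon$ is analytic. As $\varepsilon\to0$, we have $p^\varepsilon\to p^0$ in $C^1$ and $\mathtt U_\varepsilon\to\mathtt U^0$;*

*(iii) the functions $X\mapsto\varepsilon^2|\omega_n|\big(\varphi,\,p_n^\varepsilon+\varepsilon\sqrt{|\Gamma_n|/2\pi}\,X\big)$ are uniformly Lipschitz and converge to $\bar\omega$, uniformly in $(\varphi,X)$.*

The velocity is $C^{1,\alpha}$ in space and time for every $\alpha<1$, so it solves the Euler equations classically. Odd reflection turns a solution in the half-plane into a symmetric dipole in the plane. This leads to our second result.

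**Theorem 1.2.** *The Euler equations in the plane have solutions with Lipschitz, compactly supported vorticity of each of the following types.*

*(i) Leapfrogging quartets, periodic in a translating frame. They exist near every leapfrogging orbit of two coaxial point vortex pairs, with the same period and for every small core size.*

*(ii) Dipoles that are odd in $\operatorname{Re}x$, nonnegative for $\operatorname{Re}x>0$, and quasi-periodic with $d$ independent frequencies in a translating frame, for any $d\geq 1$.*

*(iii) Nonnegative quasi-periodic solutions with $d$ independent frequencies, for any $d\geq 1$.*

**Remark 1.1.**

(i) Apart from the smallness of $\varepsilon$, no parameter is excluded. When $d=1$, the Diophantine condition only says $\varpi\neq0$.

(ii) Our vorticity is not $C^1$, since its gradient vanishes on a dense open set. We do not decide whether smoother solutions exist, and we do not study stability.

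(iii) In Theorem 1.2 each half of the dipole consists of several cores, and the frequencies come from their relative motion. In [11] the frequency comes from a boundary wave on a single core.

### 1.3 Scheme of the proof of Theorem 1.1

**The profile.** In Section 2 we prescribe the vorticity as a function of the angular velocity. Its derivative contains a weight $\chi$ that vanishes near all resonances and is close to $1$ in $L^4$. At every resonance, the Hilbert transform of $\chi$ is close to one large constant.

**Spectral analysis.** Because of this last property, each critical layer acts as a strong repulsive point potential. In Section 3 we deduce that the Rayleigh operators are uniformly invertible.

**Shapes and centres.** We ask each non-resonant level curve to be an invariant torus with prescribed frequencies (Sections 4 and 5). In Section 6 we solve the linearized equation for the shapes. In a weak norm, this costs no derivative. The equation for the centres then becomes a bounded nonlocal perturbation of $\mathcal L$, which we invert approximately in Section 7 by using the symplectic structure. The moving frames and the use of approximate isotropy follow ideas of [2, 20].

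**Iteration.** A Newton scheme in analytic spaces concludes the proof in Section 8.

## 2 A radial vortex adapted to the resonances

We write $k=(\ell,j)\in\mathbb Z^d\times\mathbb Z$ and denote by $|k|$ its $\ell^1$ norm. We use a large parameter $R$, fixed in Lemma 3.1, and a parameter $\gamma$ that is small in terms of $R$.

In Sections 2 and 3, $o(1)$ refers to $\gamma\to0$ at fixed $R$ and is uniform in all other variables. Constants are independent of $\varepsilon$, $\gamma$ and $k$. Until $R$ is fixed they are also independent of $R$, unless we indicate otherwise.

Set
$$\beta=\tfrac{21}{20},\qquad \mathsf f(\Omega)=\min\{(\Omega-\Omega_1)_+/8,\ 2+\beta\}.$$
For $\Omega_1=1$, the function $\bar S(\Omega)=2\Omega-\int_0^\Omega\mathsf f$ is concave with maximum $\bar S(17)=18$. It has a unique positive zero $\bar\Omega$, near which $\bar S'=-\beta$.

### 2.1 The weight

For $j\ne0$ put $c_k=-\varepsilon^2\varpi\cdot\ell/j$ and $\varrho_k=\gamma|k|^{-d-2}$. Since $\sum\varrho_k\lesssim\gamma$, we can choose $\Omega_0=\bar\Omega+O(\gamma)$ with $|\Omega_0-c_k|\ge\varrho_k$ for all such $k$. Define
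$$\mathcal O=\bigcup_{k:\,j\ne0}(c_k-\varrho_k^5,\ c_k+\varrho_k^5).$$

**Lemma 2.1.** *There is a measurable function $\chi:\mathbb R\to[0,C(R)]$, vanishing on $\mathcal O$, such that*
$$\Big\|\frac{\chi(x)-1}{x-\Omega_0}\Big\|_{L^4(\mathbb R)}=o(1) \tag{2.1}$$
*and, for every $c\in\mathcal O$,*
$$\pi(R-1)\le\ {\rm p.v.}\!\int_{\mathbb R}\frac{c-\Omega_0}{x-\Omega_0}\,\frac{\chi(x)-1}{c-x}\,dx\ \le\pi R. \tag{2.2}$$

*Proof.* For $\operatorname{Im}z>0$ let
$$\Psi(z)=\int_{\mathcal O}\Big(\frac1{x-z}-\frac1{x-\Omega_0}\Big)dx=(z-\Omega_0)\int_{\mathcal O}\frac{dx}{(x-z)(x-\Omega_0)}.$$
The $k$-th interval of $\mathcal O$ is at distance at least $\varrho_k/2$ from $\Omega_0$, so $\int_{\mathcal O}|x-\Omega_0|^{-4}dx\lesssim\gamma$. By the theorem of M. Riesz, $\Psi/(z-\Omega_0)$ has norm $o(1)$ in the Hardy space $H^4$. Moreover $0<\operatorname{Im}\Psi<\pi$, and $\Psi$ extends continuously to $\mathcal O$ with $\operatorname{Im}\Psi=\pi$ there. Put
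$$\Phi=\frac1{(ie^{\Psi/2}-A_1)^2+A_2},\qquad A_1=\frac1{2(R^2+1)},\qquad A_2=1-A_1^2+\frac R{R^2+1}>1.$$
The point $ie^{\Psi/2}$ lies in the second quadrant, away from the poles $A_1\pm i\sqrt{A_2}$. Hence $\operatorname{Im}\Phi>0$, and $\Phi$ is a bounded Lipschitz function of $\Psi$, with bounds depending on $R$. It equals $R+i$ at $\Psi=0$, and it takes values in $(0,1)$ on $\mathcal O$.

Let $\chi$ be the boundary value of $\operatorname{Im}\Phi$. The function $(\Phi-R-i)/(z-\Omega_0)$ has norm $o(1)$ in $H^4$, which gives (2.1). Like every function in $H^4$, it is recovered from its imaginary part:
$$\frac{\Phi(z)-R-i}{z-\Omega_0}=\frac1\pi\int\frac{\chi(x)-1}{(x-\Omega_0)(x-z)}\,dx.$$
Letting $z\to c\in\mathcal O$ and taking real parts shows that the integral in (2.2) equals $\pi(R-\Phi(c))$. ∎

### 2.2 The profile

By (2.1) and the intermediate value theorem, we can choose $\Omega_1=1+o(1)$ so that
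$$S(\Omega)=2\Omega-\int_0^\Omega\mathsf f\chi$$
vanishes at $\Omega_0$. With $\lambda=\Omega_0-\Omega$, Hölder's inequality gives
$$S=\int_\Omega^{\Omega_0}(\mathsf f-2)+o(1)\lambda^{7/4}.$$
Thus $S\asymp\lambda$ on $[\frac1{100},\Omega_0]$, $S=2\Omega$ on $[0,\Omega_1]$, and
$$S\le18+o(1),\qquad S\le(\beta+o(1))\lambda. \tag{2.3}$$

Let $\Omega(s)$ solve $\Omega'=-S(\Omega)$ with $\Omega(0)=\Omega_1$. From now on $\mathsf f,\chi,S,\lambda$ are evaluated at $\Omega(s)$ unless another argument is shown. Since $1/S=1/(\beta\lambda)+O(\lambda^{-1/4})$ near $\Omega_0$, we get
$$\lambda\asymp S\asymp e^{\beta s}\quad(s\le2),\qquad \|\chi-1\|_{L^4((-\infty,2),\,ds)}=o(1). \tag{2.4}$$
Define
$$\omega_*=2\Omega+\Omega',\qquad\text{so that}\qquad \omega_*'=-\mathsf f\chi S.$$
Then $\omega_*(\log|X|)$ is a nonincreasing radial vortex, supported in the unit disc, with angular velocity $\Omega$ and mass $2\pi\Omega_1$.

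The same construction with $\chi\equiv1$ and $\Omega_1=1$ defines $\bar\omega$. This function is $C^1$ because $\mathsf f$ is continuous and $\beta>1$. Moreover $\omega_*(\log|X|)\to\bar\omega(X)$ uniformly as $\gamma\to0$.

The derivative $\omega_*'$ vanishes almost everywhere outside the closed set
$$K=\{s\le0:\ \Omega(s)\notin\mathcal O\}.$$
By (2.4), the gaps of $K$ have length $o(1)$. By construction,
$$|\pm\varepsilon^2\varpi\cdot\ell+j\Omega(s)|\ge\varrho_k^5\qquad(s\in K,\ j\ne0). \tag{2.5}$$

## 3 Spectral theory around the radial vortex

For $c\in\mathcal O$ we consider the Rayleigh potential
$$V=\frac{\omega_*'}{\Omega-c}=\frac{\mathsf f\chi S}{c-\Omega}.$$
It is bounded, but not uniformly in $c$. Since $\omega_*'=\Omega''+2\Omega'$, the classical translation mode
$$\psi_1=e^s(\Omega-c)\qquad\text{solves}\qquad\psi_1''=(1+V)\psi_1. \tag{3.1}$$

### 3.1 Coercivity

**Lemma 3.1.** *One can fix $R$ so that, for $\gamma$ small, all $c\in\mathcal O$ and all real $\psi\in H^1(\mathbb R)$,*
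$$\Big|\int V\psi^2\Big|\lesssim\|\psi\|_{H^1}^2,\qquad Q(\psi):=\int\psi'^2+\big(\tfrac52+V\big)\psi^2\gtrsim\|\psi\|_{H^1}^2.$$

*Proof.* If $c>\Omega_0$, then $0\le V\lesssim\chi$ and both bounds are clear. For $c<\Omega_0$ write
$$V=V^\flat+\mathsf f(c)W,\qquad W=\frac{\chi S\,\mathbf 1_{s\le2}}{c-\Omega},\qquad V^\flat=(\mathsf f-\mathsf f(c))W.$$
Since $\mathsf f$ is $\frac18$-Lipschitz, (2.3) gives $|V^\flat|\le(\frac94+o(1))\chi\mathbf 1_{s\le2}$. By (2.4),
$$\int\psi'^2+\big(\tfrac52+V^\flat\big)\psi^2\ge\tfrac15\|\psi\|_{H^1}^2. \tag{3.2}$$
This settles the case $c\le\Omega_1$, where $\mathsf f(c)=0$.

Now let $c=\Omega(s_c)$ with $s_c<0$. Let $\eta$ be a translate of a fixed cutoff, equal to $1$ for $|s-s_c|\le1$ and supported in $|s-s_c|\le2$. Decompose $\psi=\psi(s_c)\eta+\psi_0$.

*Step 1: estimates on $W$.* By (2.4), $|\Omega-c|\asymp|e^{\beta s}-e^{\beta s_c}|$ for $s\le2$. Hence
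$$|W|\lesssim\chi\,\mathbf 1_{s\le 2}\,(1+|s-s_c|^{-1}). \tag{3.3}$$
As $\psi_0(s_c)=0$, Hardy's inequality and (2.4) give, for every $\phi\in H^1$,
$$\int|W\psi_0\phi|\lesssim\|\psi_0\|_{H^1}\big(\|\phi\|_{L^2}+o(1)\|\phi\|_{H^1}\big). \tag{3.4}$$
We claim that
$$\int W\eta^2\,ds=\int\frac{\chi\eta^2}{c-\Omega}\,d\Omega=\pi R+O(1). \tag{3.5}$$

Let $\lambda_c=\Omega_0-c$. Let $I$ be an interval centred at $c$ whose length is a small fixed multiple of $\lambda_c$, so that $\eta=1$ for $\Omega\in I$. The region $\Omega\notin I$ contributes $O(1)$, by (3.3) and (2.4). By symmetry, $I$ contributes ${\rm p.v.}\int_I(\chi(x)-1)(c-x)^{-1}dx$. This differs from the integral in (2.2) by at most
$$\int_I\frac{|\chi(x)-1|}{|x-\Omega_0|}\,dx+\lambda_c\Big\|\frac{\chi(x)-1}{x-\Omega_0}\Big\|_{L^4}\Big\|\frac1{x-c}\Big\|_{L^{4/3}(\mathbb R\setminus I)}=o(1).$$
This proves (3.5). Since $\psi^2=\psi(s_c)^2\eta^2+\psi_0(\psi+\psi(s_c)\eta)$, we obtain
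$$\int W\psi^2=\pi R\,\psi(s_c)^2+O(\|\psi\|_{H^1}^2).$$
The upper bound follows. Together with (3.2), this also gives coercivity when $\mathsf f(c)\le f_0$, for some $f_0>0$ independent of $R$.

*Step 2: the case $\mathsf f(c)>f_0$.* The function $\psi_1$ vanishes only at $s_c$. For $\phi$ compactly supported in $\mathbb R\setminus\{s_c\}$, (3.1) gives
$$\int\phi'^2+(1+V)\phi^2=\int\psi_1^2\big((\phi/\psi_1)'\big)^2\ge0.$$
By density, $Q(\psi_0)\ge\frac32\|\psi_0\|_{L^2}^2$. On the other hand, (3.4) gives $Q(\psi_0)\ge\frac12\|\psi_0\|_{H^1}^2-C\|\psi_0\|_{L^2}^2$. Hence $Q(\psi_0)\ge C^{-1}\|\psi_0\|_{H^1}^2$. By (3.4) and (3.5),
$$Q(\psi)\ge C^{-1}\|\psi_0\|_{H^1}^2-C|\psi(s_c)|\,\|\psi_0\|_{H^1}+(\pi Rf_0-C)\,\psi(s_c)^2.$$
The constant $C$ does not depend on $R$, so it suffices to take $R$ large. ∎

### 3.2 Uniform invertibility

Set $m_j=\frac65$ for even $j$ and $m_j=\frac{21}{10}$ for odd $j$, and let $\langle j\rangle=\max(1,|j|)$. Let $\mathsf H_j$ be the space of functions on $\mathbb R$ with norm
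$$\|e^{-m_js}\psi'\|_{L^2}+\langle j\rangle\|e^{-m_js}\psi\|_{L^2}.$$
Let $\mathsf H_j^-$ be the space of distributions $F_1'+\langle j\rangle F_0$, normed by the infimum of $\|e^{-m_js}F_1\|_{L^2}+\|e^{-m_js}F_0\|_{L^2}$.

Since $m_j\notin\mathbb Z$, the Fourier transform shows that $-\partial_s^2+j^2:\mathsf H_j\to\mathsf H_j^-$ is an isomorphism, uniformly in $j\in\mathbb Z$.

**Proposition 3.2.** *Uniformly in $j\ne0$ and $c\in\mathcal O$, multiplication by $V$ is bounded from $\mathsf H_j$ to $\mathsf H_j^-$, and $-\partial_s^2+j^2+V$ is an isomorphism between these spaces.*

*Proof.* Boundedness follows from Lemma 3.1 by polarization.

Let $|j|\ge2$ and conjugate the operator by $e^{m_js}$. The real part of the resulting form is $\int|\phi'|^2+(j^2-m_j^2+V)|\phi|^2$. Since $j^2-m_j^2>\frac52$, Lemma 3.1 and the Lax–Milgram theorem apply.

Let $|j|=1$. If $\Omega_1<c<\Omega_0$, put $s_*=s_c$ and $\Upsilon=\eta\int_{s_c-2}^sV$. By (3.3) and (3.5), $|\Upsilon|\lesssim1+\big|\log|s-s_c|\big|$. In the other cases put $s_*=0$ and $\Upsilon=0$. In all cases
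$$\|\Upsilon\|_{L^2}+\|V-\Upsilon'\|_{L^\infty}\lesssim1.$$
The equation $-\psi''+(1+V)\psi=F_1'+F_0$ is equivalent to the system
$$\psi'=\Upsilon\psi+\phi-F_1,\qquad \phi'=(1+V-\Upsilon'-\Upsilon^2)\psi-\Upsilon\phi+\Upsilon F_1-F_0.$$

We claim that its propagator from $s'$ to $s\ge s'$ is $O(e^{2.07(s-s')})$. Let $I=[s_*-L,s_*+L]$, with $L$ a large constant. On $I$ the coefficients are bounded in $L^1$, so Gronwall's lemma applies. On $(0,\infty)\setminus I$ we have $V=\Upsilon=0$. On $(-\infty,0]\setminus I$, (2.3) and (2.4) give
$$y:=\frac{\psi_1'}{\psi_1}=1+\frac S{c-\Omega}\in\big[\tfrac12,\ 2.07\big].$$
There the homogeneous equation factors as $(\partial_s+y)(\partial_s-y)\psi=0$. This proves the claim.

Since $m_{\pm1}=2.1$, the claim gives injectivity. It also allows us to integrate Duhamel's formula from $-\infty$. After multiplication by $e^{-2.1s}$ the sources lie in $L^2+L^1$. Young's inequality then bounds $e^{-2.1s}(\psi,\phi)$ in $L^2\cap L^\infty$, and the first equation bounds $e^{-2.1s}\psi'$ in $L^2$. ∎

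## 4 Functional setting

We now fix $\gamma$ and a small width $\sigma_0>0$ depending on $p^0$. Constants may depend on $\gamma$ and $p^0$, but not on $\varepsilon$ or on $\sigma\in(0,\sigma_0]$. Brackets $\langle\cdot\rangle_\theta$ and $\langle\cdot\rangle_\varphi$ denote averages. The operators $\partial_\theta^{-1}$ and $\partial_\varpi^{-1}$ remove the average and return the primitive with zero average.

For $f=\sum_kf_k(s)e^{i(\ell\cdot\varphi+j\theta)}$, defined for $s\le0$ or for $s\le1$, set
$$\|f\|_{\mathcal Y_\sigma^{\alpha_0,\alpha_1}}=\sum_{k:\,j\text{ even}}e^{\sigma|k|}\|e^{-\alpha_0s}f_k\|_{L^\infty}+\sum_{k:\,j\text{ odd}}e^{\sigma|k|}\|e^{-\alpha_1s}f_k\|_{L^\infty}.$$
We abbreviate
$$\mathcal Y^\alpha_\sigma=\mathcal Y_\sigma^{\alpha,\alpha},\qquad \mathcal Y_\sigma=\mathcal Y_\sigma^{\beta,\,9/10},\qquad \mathcal M_\sigma=\mathcal Y_\sigma^{0,\,9/10}.$$
Our main space $\mathcal X_\sigma$ consists of the functions that are Lipschitz in $s$, satisfy $f_k(-\infty)=0$ for odd $j$, and have finite norm
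$$\|f\|_\sigma=\sum_ke^{\sigma|k|}|f_k(-\infty)|+\|\partial_sf\|_{\mathcal Y_\sigma}.$$
The functions of $\varphi$ alone form a subspace $\mathcal A_\sigma$. We put $\|f\|_{\sigma,1}=\|f\|_\sigma+\|\nabla_{\varphi,\theta}f\|_\sigma$. Finally, $\mathcal H_\sigma$ and $\mathcal H_\sigma^-$ have the norms $\sum e^{\sigma|k|}\|f_k\|_{\mathsf H_j}$ and $\sum e^{\sigma|k|}\|f_k\|_{\mathsf H^-_j}$.

We write $f=O_*(x)$ if $\|f\|_{\sigma-\delta}\le C\delta^{-C}x$ for all $0<\delta<\sigma$. Finitely many such estimates can be chained by subdividing $\delta$. We shall use the following facts.

**Products.** The spaces $\mathcal X_\sigma$ and $\mathcal M_\sigma$ are Banach algebras, up to equivalent norms. The second contains $\mathcal X_\sigma$, $\mathcal Y_\sigma$ and the bounded functions of $s$. It acts by multiplication on $\mathcal Y_\sigma$ and on $\mathcal Y^\alpha_\sigma$. After extension by zero, it also acts on the space with norm $\sum e^{\sigma|k|}\|e^{-m_js}f_k\|_{L^2(\mathbb R)}$. These statements follow by checking parities, since
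$$\tfrac9{10}\le\beta\le2\cdot\tfrac9{10},\qquad \tfrac{21}{10}-\tfrac65=\tfrac9{10}.$$

**Duality.** If $F$ is supported in $s\le0$, then, because $m_j>\frac{11}{10}$,
$$\Big\|\iint F\,\Theta\,ds\,d\theta\Big\|_\sigma\lesssim\|F\|_{\mathcal H^-_\sigma}\,\|(\Theta,\partial_s\Theta,\partial_\theta\Theta)\|_{\mathcal Y_\sigma^{-11/10}}. \tag{4.1}$$

**Restriction to $K$.** Let $Pf$ agree with $f$ on $K$, be affine in $s$ on each gap, and be constant on $[\max K,0]$. The gaps have length at most $1$, so $P$ is bounded on $\mathcal X_\sigma$. An estimate holds "on $K$" if it holds after applying $P$.

**Small divisors.** Put $\nu_n=\operatorname{sgn}(\Gamma_n)\varepsilon^2$ and
$$D=D_n=\nu_n\partial_\varpi+\Omega(s)\partial_\theta.$$
Define $D^{-1}$ by discarding the modes $j=0$, dividing the other modes on $K$ by $i(\nu_n\varpi\cdot\ell+j\Omega)$, and applying $P$. By (2.5) and $|\Omega'|\lesssim e^{\beta s}$, we have $D^{-1}f=O_*(\|f\|_\sigma)$. The same bound holds for $\partial_\varpi^{-1}f$ and $\nabla_{\varphi,\theta}f$.

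**Shifts.** If $\vartheta=\vartheta(\varphi,s)$ and $\delta^{-1}\|\vartheta\|_\sigma$ is small, Taylor's series in $\theta$ gives
$$\|f(\varphi,\theta+\vartheta,s)-f\|_{\sigma-\delta}\lesssim\delta^{-1}\|\vartheta\|_\sigma\|f\|_\sigma. \tag{4.2}$$

## 5 Contour dynamics reformulation and regularity estimates

### 5.1 Parametrization of the level curves

A *state* is a tuple $\mathfrak u=(w,\mu,p,\mathtt U)$ with $w_n\in\mathcal X_\sigma$, $p_n\in\mathcal A_\sigma$, $\mathtt U\in\mathcal T$ and $\mu_n=(a_n,b_n)$. Here $a_n\in\mathbb R$, and $b_n$ is a real Lipschitz function of $s\le0$ with $b_n(0)=0$. We put $|\mu|=|a|+\|b'\|_{L^\infty}$ and
$$\|\mathfrak u\|_\sigma=\|w\|_{\sigma,1}+|\mu|+\|p\|_{\sigma,1}+|\mathtt U|,\qquad \mathfrak u^0=(0,0,p^0,\mathtt U^0).$$
We often omit the index $n$. For $s>0$ we set $b=0$ and $w=(1-s)_+\,w|_{s=0}$.

A state near $\mathfrak u^0$ defines a vorticity $\omega=\sum\omega_n$ by
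$$Z_n=s+i\theta+b_n+w_n,\qquad x_n=p_n+\varepsilon r_ne^{Z_n},\qquad \omega_n(\varphi,x_n)=\nu_n^{-1}(1+a_n)\,\omega_*(s). \tag{5.1}$$
The radius $r_n=r_n(\mu_n)>0$ is determined by
$$\pi r_n^2(1+a_n)\int|\omega_*'|e^{2s+2b_n}ds=|\Gamma_n|.$$
The map $Z_n$ is a bi-Lipschitz homeomorphism of the cylinder, with Jacobian $J=\operatorname{Im}(\bar Z_sZ_\theta)$. If $\|b'\|_{L^\infty}\le\beta-1$, then
$$|\nabla_x\omega_n|\lesssim\varepsilon^{-3}e^{\beta s-s-b}\,\mathbf 1_{s\le 0}\lesssim\varepsilon^{-3}, \tag{5.2}$$
with constants independent of $\gamma$.

Let $\Delta_{n,s}$ be the region enclosed by the curve $x_n(\varphi,\cdot,s)$. Then
$$\omega_n=\int_K\mathbf 1_{\Delta_{n,s}}\,d\mathfrak m_n(s),\qquad d\mathfrak m_n=\nu_n^{-1}(1+a_n)|\omega_*'|\,ds. \tag{5.3}$$
The area of $\Delta_{n,s}$ is $\pi\varepsilon^2r_n^2e^{2s+2b}\mathtt A$, where $\mathtt A=\langle e^{2\operatorname{Re}w}\operatorname{Im}Z_\theta\rangle_\theta$. We call the state *normalized* if $\mathtt A=1$ for all $\varphi$ and $s\le0$. In that case $\int\omega_n=\Gamma_n$. Replacing $w$ by $w-\frac12\log\mathtt A$ normalizes any state.

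Let $u$ be the velocity generated by $\omega$. We define
$$\mathcal V_n=\nu_n\frac{u(x_n)-u(p_n)}{x_n-p_n},\qquad E_n=D_nZ_n-\mathcal V_n,\qquad \mathcal C_n=\partial_\varpi p_n+\mathtt U-u(p_n).$$
Then
$$\mathbf e_n:=\nu_n^{-1}D_nx_n+\mathtt U-u(x_n)=\mathcal C_n+\nu_n^{-1}(x_n-p_n)E_n. \tag{5.4}$$
Suppose that $\mathcal C=0$ and that $E=0$ on $K$. For $s\in K$, the paths $\mathtt Ut+x_n(\varpi t,\theta+\nu_n^{-1}\Omega(s)t,s)$ are then particle trajectories. The regions in (5.3) are transported by the flow, so $\omega(\varpi t,x-\mathtt Ut)$ solves (1.1).

Our goal is therefore to find a normalized state for which the error
$$\mathfrak e=\mathfrak e_\sigma(\mathfrak u)=\|PE\|_\sigma+\varepsilon\|\mathcal C\|_\sigma$$
vanishes.

### 5.2 Regularity estimates

Let $f$ be bounded and supported in $s\le0$, and regard it as a function of $X=e^Z$. Let $u_f$ be its Biot–Savart velocity in the plane, and set
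$$\mathcal Bf=\frac{u_f(X)-u_f(0)}X\Big|_{X=e^Z}.$$

**Lemma 5.1.** *Let $\|w\|_{\sigma,1}+\|b'\|_{L^\infty}$ be small. Then $\mathcal B$ is bounded from $\mathbb R\oplus\mathcal Y_\sigma$ to $\mathcal X_\sigma$ and from $\mathcal Y^{1/5}_\sigma$ to $\mathcal Y^0_\sigma$. The map $f\mapsto u_f(0)$ is bounded from these spaces to $\mathcal A_\sigma$. These operators depend smoothly on $(w,b)$, with uniform bounds.*

*Proof.* The equation $2\partial_Xu_f=if$ becomes $2(\partial_Z+1)v=if$ for $v=\mathcal Bf$. In the variables $(s,\theta)$,
$$2\partial_Z=iJ^{-1}(\bar Z_\theta\partial_s-\bar Z_s\partial_\theta).$$
This is $\partial_s-i\partial_\theta$ up to coefficients that are small in $\mathcal M_\sigma$, smooth in $(w,b)$, and zero for $s>1$.

On $s\le1$ write $f=f_\infty+\tilde f$, where $f_\infty$ is the constant part. We first solve $2(\partial_Z+1)\tilde v=i\tilde f$ there. When $w=b=0$ the equation reads
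$$\tilde v_k'+(j+2)\tilde v_k=i\tilde f_k.$$
We integrate from $-\infty$ if $j\ge-2$, and from $s=1$ with zero data if $j\le-3$. The exponents of our weights lie in $(0,2)$ for even $j$ and in $(0,1)$ for odd $j$. Hence the weighted kernels have $L^1$ norm $O(\langle j\rangle^{-1})$, and $\tilde v,\partial_s\tilde v,\partial_\theta\tilde v$ are bounded in the same space as $\tilde f$. A Neumann series gives the same bounds for small $(w,b)$, with smooth dependence.

Now put
$$v=\tfrac i2f_\infty+q(\varphi)e^{\bar Z-Z}+\tilde v.$$
The middle term is annihilated by $\partial_Z+1$. We choose $q$ so that the mode $j=-2$ of $v$ vanishes at $s=1$. Only the modes $j\ge-1$ remain there. Thus $Xv$ extends to $s\ge1$ as a bounded series in the powers $\bar X^{-j-1}$.

The function $Xv$ is continuous, vanishes at $0$, and satisfies $2\partial_X(Xv)=if$. By Liouville's theorem, $Xv=u_f-u_f(0)$. Finally, $-u_f(0)$ is the constant term of the exterior series. ∎

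**Lemma 5.2.** *In a fixed neighbourhood of $\mathfrak u^0$,*
$$\mathcal V=(1+a)\mathcal B\omega_*+\varepsilon^2\mathcal E(\mathfrak u),\qquad u(p)=\varepsilon^{-1}u^{\rm s}(w,\mu)+u^{\rm e}(\mathfrak u).$$
*The maps $\mathcal E$, with values in $\mathcal X_\sigma$, and $u^{\rm s},u^{\rm e}$, with values in $\mathcal A_\sigma$, are smooth with uniformly bounded derivatives. When $w=0$ and $\mu=0$, we have $\mathcal B\omega_*=i\Omega$, $u^{\rm s}=0$ and $u^{\rm e}=\mathcal F(p)$.*

*Proof.* The first terms are the self-induced contributions. They are given by Lemma 5.1 and scaling.

The other contributions have kernels $\nabla_x^\perp G$ or $\nabla_x^\perp G_{\rm reg}$. These are antiholomorphic in $x$ and real-analytic near $(p^0_n,p^0_m)$. Expand them in power series about that point. The coefficients are in $\mathcal A_{\sigma_0}$ and grow at most geometrically. The function $e^Z$ belongs to $\mathcal X_\sigma$ and depends smoothly on $(w,b)$, since $\frac9{10}<1$. The series are integrated against $\pm r_m^2(1+a_m)\omega_*e^{2\operatorname{Re}Z_m}J_m\,ds\,d\theta$, and
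$$\frac{\bar x_n-\bar p_n}{x_n-p_n}=e^{-2i\theta+\bar w_n-w_n}\in\mathcal X_\sigma.$$
The bounds now follow from the algebra property. The last assertion is the mean value property. ∎

### 5.3 Linearization

We call a normalized state *admissible* if $\|\mathfrak u-\mathfrak u^0\|_\sigma\le2\varepsilon^{1/2}$. Until the end of Section 7, the state is admissible and $\varepsilon$ is small.

Write $h\wedge h'=\operatorname{Im}(\bar hh')$ and
$$[h,h']=e^{2\operatorname{Re}w}\,h\wedge h',\qquad Z^\perp=-ie^{-2\operatorname{Re}w}Z_\theta/|Z_\theta|^2.$$
Then $[Z^\perp,Z_\theta]=1$. A variation $h$ of $w$ decomposes as
$$h=\xi Z_\theta+\rho Z^\perp,\qquad \xi=[Z^\perp,h],\quad\rho=[h,Z_\theta].$$
An integration by parts gives $d\mathtt A[h]=2\langle\rho\rangle_\theta$.

By (5.3), the variation of the rescaled vorticity $\omega_*$ at fixed $X$, and its density with respect to $ds\,d\theta$, are
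$$\mathfrak f(\rho)=-\omega_*'e^{-2\operatorname{Re}w}J^{-1}\rho,\qquad F(\rho)=-\omega_*'e^{2s+2b}\rho.$$
Both depend only on $\rho|_K$. We introduce the weak seminorm
$$|\rho|_\sigma^-=\|F(\rho)\|_{\mathcal H^-_\sigma}\lesssim\|\rho\|_\sigma.$$

**Lemma 5.3.** *The derivatives in the direction $(h,\hat\mu,\hat p,\hat{\mathtt U})$ are*
$$dE=(D-M)h-\widehat{\mathcal V},\qquad \widehat{\mathcal V}=\mathsf V\rho+\partial_\mu\mathcal V\hat\mu+\partial_p\mathcal V\hat p,$$
$$d\mathcal C=\partial_\varpi\hat p+\hat{\mathtt U}-\mathsf C\rho-\partial_\mu(u(p))\hat\mu-\partial_p(u(p))\hat p.$$
*Here $M$ is a real-linear multiplication operator and $\mathsf V\rho=(1+a)\mathcal B\mathfrak f(\rho)+\varepsilon^2\mathsf E\rho$. The operators $\mathsf V,\mathsf E,\mathsf C$ act pointwise in $\varphi$, and the following hold.*

*(i) $\|\mathsf E\rho\|_\sigma+\varepsilon\|\mathsf C\rho\|_\sigma\lesssim|\rho|^-_\sigma$.*

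*(ii) If $f$ is $E$ or one of the three terms of $\widehat{\mathcal V}$, then $\langle[f,Z_\theta]\rangle_\theta=0$.*

*(iii) There is a real function $T=O_*(1)$ such that, on $K$,*
$$(D-M)h=(D\xi+T\rho)Z_\theta+(D\rho)Z^\perp+O_*(\mathfrak e\|h\|_\sigma).$$
*At $\mathfrak u^0$ we have $T=-\Omega'+O_*(\varepsilon^2)$.*

*Proof.* By (5.2) the velocity is $C^1$. Write $\mathcal V=v\circ Z$, where $v$ is the relative velocity field in the logarithmic variable. Varying $w$ moves the evaluation point, which gives $Mh=v_Zh+v_{\bar Z}\bar h$. It also changes the vorticity by $\nu^{-1}(1+a)\mathfrak f(\rho)$, and $\mathsf V\rho$, $\mathsf C\rho$ are the resulting changes of velocity.

For (i), apply (4.1). The test functions are the monomials from the proof of Lemma 5.2 and, for the self-induced part of $\mathsf C$, the function $e^{-\bar Z}$.

For (ii), note that $\langle[\mathcal V,Z_\theta]\rangle_\theta$ is a multiple of the flux of a divergence-free field through a closed curve. It therefore vanishes for every state, and so do its derivatives in $\mu$ and $p$. The same flux argument applies to $\mathsf V\rho$. Finally, $2\langle[DZ,Z_\theta]\rangle_\theta=\nu\partial_\varpi\mathtt A=0$.

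For (iii), we have
$$v_Z=\tfrac i2(1+a)\omega_*-\mathcal V,\qquad v_{\bar Z}=(\partial_\theta\mathcal V-v_ZZ_\theta)/\bar Z_\theta.$$
Hence $M=O_*(1)$ and $\operatorname{tr}M=-2\operatorname{Re}\mathcal V$. It follows that
$$D[h,h']=[(D-M)h,h']+[h,(D-M)h']+2(\operatorname{Re}E)[h,h'].$$
Moreover $(D-M)Z_\theta=\partial_\theta E$. Taking $h=Z^\perp$ and $h'=Z_\theta$ gives $[(D-M)Z^\perp,Z_\theta]=O_*(\mathfrak e)$ on $K$. This proves the formula, with $T=[Z^\perp,(D-M)Z^\perp]$. At $\mathfrak u^0$ we have $Z^\perp=1$, and both $v_Z$ and $v_{\bar Z}$ equal $\frac i2\Omega'+O_*(\varepsilon^2)$. ∎

## 6 Solution of the linearized equation for the shapes

The first estimate below, which has no loss of analyticity, is the purpose of Sections 2 and 3.

**Proposition 6.1.** *For real $g=(g_n)\in\mathcal X_\sigma^N$, the system*
$$D\rho-[\mathsf V\rho,Z_\theta]=g-\langle g\rangle_\theta\ \text{ on }K,\qquad\langle\rho\rangle_\theta=0, \tag{6.1}$$
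*has a solution $\rho=\mathcal Sg$, linear in $g$, with*
$$|\mathcal Sg|^-_\sigma\lesssim\|g\|_\sigma,\qquad \mathcal Sg=O_*(\|g\|_\sigma).$$
*Any solution in $\mathcal X_{\sigma'}^N$, with $\sigma'>0$, agrees with it on $K$.*

*Proof.* It is enough to treat one vortex, with $\mathsf V\rho$ replaced by $(1+a)\mathcal B\mathfrak f(\rho)$. The term $\varepsilon^2\mathsf E$ is then restored by a Neumann series, using Lemma 5.3(i).

*Step 1: the stream function.* In the variables $(s,\theta)$, the equation $\Delta_X\psi=\mathfrak f(\rho)$ reads
$$\operatorname{div}(A\nabla\psi)=F(\rho),\qquad A=J(\nabla Z)^{-1}(\nabla Z)^{-\top}. \tag{6.2}$$
The matrix $A-I$ vanishes for $s>1$ and has norm $O(\varepsilon^{1/2})$ in $\mathcal M_\sigma$. So $\operatorname{div}((A-I)\nabla\,\cdot\,)$ has norm $O(\varepsilon^{1/2})$ from $\mathcal H_\sigma$ to $\mathcal H^-_\sigma$. In particular, the left side of (6.2) defines an isomorphism between these spaces.

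Suppose that $\mathfrak f(\rho)$ is bounded and that $\psi\in\mathcal H_{\sigma'}$ solves (6.2). Then $\psi=o(|X|)$ at the origin, and its $j$-th mode is $O(|X|^{m_j})$ at infinity. Hence $\psi$ is the Newtonian potential of $\mathfrak f(\rho)$ minus its affine Taylor polynomial at $0$. Consequently
$$[\mathcal B\mathfrak f(\rho),Z_\theta]=-e^{-2s-2b}\partial_\theta\psi. \tag{6.3}$$

*Step 2: the Rayleigh equation.* Let $g^\flat=e^{2s+2b}\partial_\theta^{-1}g$, extended to $s>0$ in the same way as $w$. Then $\|g^\flat\|_{\mathcal H_\sigma}\lesssim\|g\|_\sigma$. By (6.3), equation (6.1) becomes
$$\rho=-e^{-2s-2b}D^{-1}\partial_\theta\big((1+a)\psi-g^\flat\big)\quad\text{on }K. \tag{6.4}$$
Let $\mathbf V$ multiply the mode $k$ by the potential $V$ with $c=-\nu_n\varpi\cdot\ell/j\in\mathcal O$, and by $0$ if $j=0$. Then (6.4) gives $F(\rho)=\mathbf V((1+a)\psi-g^\flat)$, and (6.2) becomes
$$-\operatorname{div}(A\nabla\psi)+(1+a)\mathbf V\psi=\mathbf Vg^\flat.$$
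By Proposition 3.2 and a Neumann series, this equation has a unique solution, and $\|\psi\|_{\mathcal H_\sigma}\lesssim\|g\|_\sigma$. The same argument at width $\sigma'$ proves uniqueness. We define $\rho$ by (6.4) and by $\rho=P\rho$. Since $\mathbf V$ is bounded, $|\rho|_\sigma^-\lesssim\|g\|_\sigma$.

*Step 3: regularity.* We have $|\psi_k(s)|\lesssim e^{6s/5}\|\psi_k\|_{\mathsf H_j}$ for $s\le0$. Since
$$\beta+\tfrac65-2-2\|b'\|_{L^\infty}>\tfrac15,$$
(6.4) and (2.5) bound $\mathfrak f(\rho)$ in $\mathcal Y^{1/5}_{\sigma-\delta}$. Thus (6.3) is valid, and
$$\rho=D^{-1}\big(g+(1+a)[\mathcal B\mathfrak f(\rho),Z_\theta]\big).$$
By Lemma 5.1, $\rho\in\mathcal Y^0_{\sigma-2\delta}$, so $\mathfrak f(\rho)\in\mathcal Y_{\sigma-2\delta}$. A second application gives $\rho\in\mathcal X_{\sigma-3\delta}$. Each step costs a power of $\delta^{-1}$. ∎

We can now solve for the whole variation $h$. Given $\hat\mu$ and $\hat p$, and with $e=PE$ or $e=0$, we set
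$$\begin{gathered}\rho=\mathcal S[\partial_\mu\mathcal V\hat\mu+\partial_p\mathcal V\hat p-e,\,Z_\theta],\qquad \Xi=[Z^\perp,\widehat{\mathcal V}-e]-T\rho,\\ h=(D^{-1}\Xi)Z_\theta+\rho Z^\perp,\qquad \kappa=\langle\Xi\rangle_\theta.\end{gathered} \tag{6.5}$$
By Lemma 5.3, on $K$,
$$e+dE+\kappa Z_\theta=O_*\big(\mathfrak e\,(\|e\|_\sigma+|\hat\mu|+\varepsilon^2\|\hat p\|_\sigma)\big). \tag{6.6}$$
The tangential term $\kappa(\varphi,s)Z_\theta$ will be removed in Section 8.

## 7 Solution of the linearized equation for the centres

A displacement $q$ of the centres produces the normal variation $\rho(q)=\mathcal S[\partial_p\mathcal Vq,Z_\theta]$, with $|\rho(q)|^-_\sigma\lesssim\varepsilon^2\|q\|_\sigma$. The effective operator for the centres is
$$\widetilde{\mathcal L}q=\partial_\varpi q-\partial_p(u(p))q-\mathsf C\rho(q).$$
We call an operator *small* if its norm on $\mathcal A_{\sigma'}$ is $O(\varepsilon^{1/2})$ for all $\sigma'\le\sigma$. By Lemmas 5.2 and 5.3, $\widetilde{\mathcal L}-\mathcal L$ is small. Inverting $\mathcal L$ loses derivatives, so we also need the structure of this perturbation.

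### 7.1 The frame of the point vortex torus

Let $d_1=d+\dim\mathcal T$ and $d_2=2N-d_1$. Let $Y$ be the matrix whose $d_1$ columns $Y_i$ are $\partial_{\varphi_1}p,\dots,\partial_{\varphi_d}p$, followed by a basis of $\mathcal T$. We write $Y^0$ when $p=p^0$.

By (H1) we have $d_2=d_1$, except in the plane with $\sum\Gamma_n\ne0$, where $d_2=d$. In every case,
$$\sum_n\Gamma_n\,Y_{i,n}\wedge Y_{i',n}=0\quad\text{if }i\le d_2\text{ and both columns are translations.} \tag{7.1}$$

Define $\mathsf Y^0q=\big(\sum_n\Gamma_nY^0_{i,n}\wedge q_n\big)_{i\le d_2}$. We have $\mathcal LY^0=0$. Since (1.2) is Hamiltonian, it follows that $\partial_\varpi(\mathsf Y^0q)=\mathsf Y^0\mathcal Lq$. Thus $\mathsf Y^0Y^0$ is constant. Its average vanishes by integration by parts and (7.1). Counting dimensions, $\ker\mathsf Y^0=\operatorname{range}Y^0$.

Let $\mathsf N$ be an analytic right inverse of $\mathsf Y^0$. Then $(Y^0,\mathsf N)$ is a frame, and $\mathcal L\mathsf N=Y^0\mathsf T$ for an analytic matrix $\mathsf T$. Define $\Pi$ by $\Pi Y^0=I$ and $\Pi\mathsf N=0$.

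If $q=Y^0\alpha+\mathsf N\eta$ is as in (H2), then $\eta$ is constant and $\partial_\varpi\alpha+\mathsf T\eta=-(v,\mathtt U')$. Therefore
$$\text{the first }d\text{ rows of }\langle\mathsf T\rangle_\varphi\text{ have rank }d. \tag{7.2}$$

### 7.2 Symplectic identities

A variation $(q,h)$ of $(p,w)$ moves the curves by $\hat x=q+(x-p)h$. Its flux is
$$\mathsf R(\hat x)=\hat x\wedge x_\theta=\partial_\theta(q\wedge x)+\varepsilon^2r^2e^{2s+2b}\rho.$$
For $i\le d$ let $\hat x_i=\partial_{\varphi_i}x$ and $\rho_i=[\partial_{\varphi_i}w,Z_\theta]$. For $d<i\le d_1$ let $\hat x_i$ be the translation $Y_i$, with $\rho_i=0$. The fluxes $\mathsf R_i=\mathsf R(\hat x_i)$ have zero $\theta$-average, because the state is normalized. We set
$$B_i(\hat x)=\sum_n\int_Kd\mathfrak m_n\int_{\mathbb T}(\partial_\theta^{-1}\mathsf R_i)\,\mathsf R(\hat x)\,d\theta,\qquad i\le d_2.$$

Let $\mathsf Yq$ be the vector $(B_i)_{i\le d_2}$ for the variation with displacement $q$ and $\rho=0$. Let $\mathsf Bq$ be the same vector for $\rho=\rho(q)$. Then $\mathsf Y$ is multiplication by a matrix. We have
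$$\int_{\mathbb T}(q'\wedge x)\,\partial_\theta(q\wedge x)\,d\theta=|\Delta_{n,s}|\,q'\wedge q.$$
Together with (4.1), this shows that $\mathsf Y-\mathsf Y^0$ and $\mathsf B-\mathsf Y^0$ are small.

**Lemma 7.1.** *The following estimates hold.*

*(i) $|\langle\mathsf Y\mathcal C\rangle_\varphi|\lesssim\varepsilon^{-1}\|PE\|_\sigma$.*

*(ii) $B_i(\hat x_{i'})=O_*(\varepsilon^{-2}\mathfrak e)$ for $i\le d_2$ and $i'\le d_1$.*

*(iii) $\partial_\varpi\mathsf Bq=\mathsf Y\widetilde{\mathcal L}q+O_*(\varepsilon^{-2}\mathfrak e\|q\|_\sigma)$.*

*Proof.* *Step 1: exactness.* We first show that
$$\langle B_i(\hat x_{i'})\rangle_\varphi=0. \tag{7.3}$$
For two translations this is (7.1). For one translation and one angle, the quantity is a $\varphi$-derivative of a component of $\int x\,\omega\,dx$.

For two angles, fix $(n,s)$. Consider the 2-form $\int(\partial_\theta^{-1}\mathsf R)\mathsf R'\,d\theta$ on strictly star-shaped curves of fixed area. It does not depend on the parametrization. Near a given curve, use polar coordinates about a fixed centre. The flux is then the variation of half the squared radius, so the form has constant coefficients and is closed. Our family of curves over $\mathbb T^d$ is homotopic to a constant family: replace $(p,w)$ by $(tp,tw)$, $0\le t\le1$, and normalize. Stokes' theorem gives (7.3).

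Let $\psi$ be the stream function of $\omega$. Since $u\wedge x_\theta=-\partial_\theta(\psi(x))$, (5.3) and (5.4) give
$$B_i(\mathbf e)=B_i(\partial_\varpi x+\mathtt U)-\int\psi\,\hat\omega_i\,dx,$$
where $\hat\omega_i$ is the variation of $\omega$ under $\hat x_i$. The last integral is $\partial_{\varphi_i}(\frac12\int\psi\omega)$ for an angle, and zero for a translation. By (7.3), $\langle B_i(\mathbf e)\rangle_\varphi=0$. Inserting the right side of (5.4) gives (i), because $\mathfrak m_n$ has mass $O(\varepsilon^{-2})$ while $\mathsf R_i$, $x_\theta$ and $x-p$ are $O(\varepsilon)$.

*Step 2: conservation.* Let $\hat x$ be a variation with $\langle\rho\rangle_\theta=0$. Denote by $\hat\omega,\hat\psi,\hat{\mathbf e}$ the corresponding variations of $\omega,\psi,\mathbf e$. Since $\operatorname{div}u=0$,
$$\nu^{-1}D\,\mathsf R(\hat x)=-\partial_\theta(\hat\psi(x))+\hat{\mathbf e}\wedge x_\theta+\hat x\wedge\partial_\theta\mathbf e.$$
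We use this identity for $\hat x$ and for $\hat x_i$ to compute $\partial_\varpi B_i(\hat x)$. The stream function terms add up to $\int(\hat\psi\hat\omega_i-\hat\psi_i\hat\omega)\,dx$, which vanishes because $G$ is symmetric.

On $K$, both $\partial_\theta\mathbf e$ and $\hat{\mathbf e}_i$ are $O_*(\varepsilon^{-1}\mathfrak e)$, since $\hat{\mathbf e}_i$ is $\partial_{\varphi_i}\mathbf e$ or $0$. Hence
$$\partial_\varpi B_i(\hat x)=B_i(\hat{\mathbf e})+O_*\big(\varepsilon^{-2}\mathfrak e\,(\|q\|_\sigma+\varepsilon\|h\|_\sigma)\big).$$
Taking $\hat x=\hat x_{i'}$, using (7.3) and applying $\partial_\varpi^{-1}$ gives (ii).

For (iii), take $h$ from (6.5) with $\hat p=q$, $\hat\mu=0$ and $e=0$. Then
$$\hat{\mathbf e}=\widetilde{\mathcal L}q+\nu^{-1}(x-p)(dE+hE).$$
By (6.6), the last term equals $-\nu^{-1}\kappa x_\theta+O_*(\mathfrak e\|q\|_\sigma)$ on $K$. The tangential part has no flux, and (iii) follows. ∎

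**Lemma 7.2.** *There are small operators $\mathcal K_1,\mathcal K_2$, acting only on the first $d$ components of their argument, such that*
$$\widetilde{\mathcal L}(Y\alpha)=(Y+\mathcal K_1)\partial_\varpi\alpha+O_*(\varepsilon^{-2}\mathfrak e\|\alpha\|_\sigma),\qquad \mathsf B(Y\alpha)=\mathcal K_2\partial_\varpi\alpha+O_*(\varepsilon^{-2}\mathfrak e\|\alpha\|_\sigma).$$

*Proof.* Differentiate $E$ and $\mathcal C$ in $\varphi_i$, or use translation invariance. By Lemma 5.3,
$$D\rho_i-[\mathsf V\rho_i+\partial_p\mathcal VY_i,Z_\theta]=O_*(\mathfrak e)\ \text{ on }K,\qquad \partial_\varpi Y_i-\partial_p(u(p))Y_i-\mathsf C\rho_i=O_*(\varepsilon^{-1}\mathfrak e).$$
Multiply the first identity by $\alpha_i(\varphi)$ and sum over $i$. By uniqueness in Proposition 6.1, on $K$,
$$\rho(Y\alpha)=\sum_i\alpha_i\rho_i-\mathcal S\Big(\nu\sum_i\rho_i\,\partial_\varpi\alpha_i\Big)+O_*(\mathfrak e\|\alpha\|_\sigma).$$
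Insert this in the definitions of $\widetilde{\mathcal L}$ and $\mathsf B$. The middle term defines $\mathcal K_1$ and $\mathcal K_2$. They are small by the weak estimate for $\mathcal S$, because $|\nu|=\varepsilon^2$. The other terms are handled by the second identity above and by Lemma 7.1(ii). ∎

### 7.3 An approximate inverse

Let $\widetilde{\mathsf N}$ be the matrix, close to $\mathsf N$, defined by $\Pi\widetilde{\mathsf N}=0$ and $\mathsf Y\widetilde{\mathsf N}=I$.

**Proposition 7.3.** *For $f\in\mathcal A_\sigma^N$ there are $q$, $\hat{\mathtt U}\in\mathcal T$ and $\Lambda\in\mathbb R^{d_2}$, linear in $f$ and of size $O_*(\|f\|_\sigma)$, such that*
$$\widetilde{\mathcal L}q+\hat{\mathtt U}=f+\widetilde{\mathsf N}\Lambda+O_*(\varepsilon^{-2}\mathfrak e\|f\|_\sigma).$$

*Proof.* For a constant $\eta_0\in\mathbb R^{d_2}$, consider the system
$$\Pi(Y+\mathcal K_1)\zeta+\Pi\widetilde{\mathcal L}(\mathsf N\eta)=\Pi f,\qquad \mathcal K_2\zeta+\mathsf B(\mathsf N\eta)=\partial_\varpi^{-1}(\mathsf Yf)+\eta_0.$$
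It contains no derivative of $(\zeta,\eta)$, because $\Pi\mathsf N=0$. Its left side is $(\zeta+\mathsf T\eta,\ \eta)$ plus a small operator, so a Neumann series solves it. By (7.2), we can choose $\eta_0$, linearly in $f$ and with a uniform bound, so that $\langle\zeta\rangle_\varphi=(0,\hat{\mathtt U})$ for some $\hat{\mathtt U}\in\mathcal T$.

Put $q=Y\partial_\varpi^{-1}\zeta+\mathsf N\eta$ and $\mathsf r=\widetilde{\mathcal L}q+\hat{\mathtt U}-f$. The following identities hold up to the stated error. By Lemma 7.2,
$$\Pi\mathsf r=0,\qquad\mathsf Bq=\partial_\varpi^{-1}(\mathsf Yf)+\eta_0.$$
By Lemma 7.1(iii), $\mathsf Y\widetilde{\mathcal L}q=\mathsf Yf-\langle\mathsf Yf\rangle_\varphi$. By Lemma 7.1(ii), $\mathsf Y\hat{\mathtt U}=0$. Hence $\mathsf r=\widetilde{\mathsf N}\Lambda$ with $\Lambda=-\langle\mathsf Yf\rangle_\varphi$. ∎

## 8 Nash–Moser iteration

### 8.1 The iterative step

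**Proposition 8.1.** *There is $C_*$ with the following property, for all small $\varepsilon$. Let $\sigma\ge\sigma_0/2$ and $0<\delta\le\sigma_0/4$. Let $\mathfrak u$ be normalized, with*
$$\|\mathfrak u-\mathfrak u^0\|_\sigma\le\varepsilon^{1/2},\qquad C_*\delta^{-C_*}\varepsilon^{-2}\mathfrak e\le\varepsilon^{1/2}.$$
*Then there is a normalized state $\mathfrak u^+$ with*
$$\|\mathfrak u^+-\mathfrak u\|_{\sigma-\delta}\le C_*\delta^{-C_*}\varepsilon^{-2}\mathfrak e,\qquad \mathfrak e_{\sigma-\delta}(\mathfrak u^+)\le C_*\delta^{-C_*}\varepsilon^{-2}\mathfrak e^2.$$

*Proof.* *Step 1: the linear correction.* We use (6.5) with $e=PE$. For given $\hat\mu$, the equation $\mathcal C+d\mathcal C=0$ reads $\widetilde{\mathcal L}\hat p+\hat{\mathtt U}=f$, where
$$f=-\mathcal C+\partial_\mu(u(p))\hat\mu+\mathsf C\mathcal S[\partial_\mu\mathcal V\hat\mu-e,Z_\theta],\qquad\|f\|_\sigma\lesssim\varepsilon^{-1}(\mathfrak e+|\hat\mu|).$$
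Let $(\hat p,\hat{\mathtt U},\Lambda)$ be given by Proposition 7.3. We now choose $\hat\mu=(\hat a,\hat b)$ so that $\langle\kappa\rangle_\varphi=0$.

When $w=0$ we have $\mathcal B\omega_*=i\widetilde\Omega(s)$, where $\widetilde\Omega'=(1+b')(\omega_*-2\widetilde\Omega)$ and $\widetilde\Omega(-\infty)=\Omega_0$. Therefore $\partial_\mu\mathcal V=i\mathcal J+O(\varepsilon^{1/2})$, with
$$\mathcal J\hat\mu=\hat a\,\Omega+y,\qquad y'+2y=\Omega'\hat b',\qquad y(-\infty)=0.$$
The map $\mathcal J$ is an isomorphism onto the real functions of $s$ in $\mathcal X_\sigma$. Indeed, the value at $-\infty$ determines $\hat a$. Then $\hat b'=(y'+2y)/\Omega'$ is bounded, because $|\Omega'|\asymp e^{\beta s}$.

Since $Z_\theta=i+O(\varepsilon^{1/2})$, we have $[\partial_\mu\mathcal V\hat\mu,Z_\theta]=O(\varepsilon^{1/2}|\hat\mu|)$. Also $\partial_p\mathcal V\hat p=O_*(\varepsilon(\mathfrak e+|\hat\mu|))$. Hence $\rho=O_*(\mathfrak e+\varepsilon^{1/2}|\hat\mu|)$. The norm of a function of $s$ alone does not depend on the width. Using these bounds with the fixed loss $\sigma_0/4$, we get
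$$\langle\kappa\rangle_\varphi=\mathcal J\hat\mu+O(\mathfrak e+\varepsilon^{1/2}|\hat\mu|).$$
This affine function of $\hat\mu$ has a zero with $|\hat\mu|\lesssim\mathfrak e$. For that choice, $h$, $\kappa$, $\varepsilon\hat p$ and $\varepsilon\hat{\mathtt U}$ are all $O_*(\mathfrak e)$.

*Step 2: the new state.* Add the correction to $\mathfrak u$ and normalize. Since $\langle\rho\rangle_\theta=0$, the normalization changes $w$ by $O_*(\mathfrak e^2)$. We mark the resulting state with a tilde. Taylor's formula, Lemma 5.2, (6.6) and Proposition 7.3 give
$$\widetilde E+\kappa\widetilde Z_\theta=O_*(\mathfrak e^2)\ \text{ on }K,\qquad \varepsilon(\widetilde{\mathcal C}-\widetilde{\mathsf N}\Lambda)=O_*(\varepsilon^{-2}\mathfrak e^2).$$
Here $\widetilde{\mathsf N}$ is still the matrix of Section 7.3 for the state $\mathfrak u$.

Let $\vartheta=\nu^{-1}\partial_\varpi^{-1}\kappa=O_*(\varepsilon^{-2}\mathfrak e)$. We define $\mathfrak u^+$ by reparametrizing the curves:
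$$Z^+(\varphi,\theta,s)=\widetilde Z(\varphi,\theta+\vartheta,s).$$
This does not change the vorticity, the areas or $\widetilde{\mathcal C}$, and
$$E^+=(\widetilde E+\kappa\widetilde Z_\theta)(\varphi,\theta+\vartheta,s).$$
By (4.2), we obtain the bound on $\mathfrak u^+-\mathfrak u$, together with $\|PE^+\|_{\sigma-\delta}\lesssim\delta^{-C}\mathfrak e^2$. In particular $\mathfrak u^+$ is admissible.

*Step 3: the constant $\Lambda$.* Apply Lemma 7.1(i) to $\mathfrak u^+$. Since $\langle\mathsf Y^+\widetilde{\mathsf N}\rangle_\varphi=I+O(\varepsilon^{1/2})$, it gives $\varepsilon|\Lambda|\lesssim\delta^{-C}\varepsilon^{-2}\mathfrak e^2$. This completes the estimate of the new error. ∎

### 8.2 Initialization

**Lemma 8.2.** *There is a normalized state $\mathfrak u_0$ such that, at width $\frac34\sigma_0$, we have $\|\mathfrak u_0-\mathfrak u^0\|\lesssim\varepsilon^2$ and $\mathfrak e(\mathfrak u_0)\lesssim\varepsilon^3$.*

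*Proof.* At $\mathfrak u^0$ we have $\mathcal C=0$ and $E=-\varepsilon^2\mathcal E$. Apply (6.5) with $\hat\mu=0$, $\hat p=0$ and $e=PE$. This gives $h=O_*(\varepsilon^2)$.

At this state, $\mathcal E$ and $\mathsf E\rho$ are series in $\bar X^m/X$ with $m\ge1$. They therefore contain only the modes $j\le-2$. The operator $\mathcal B\mathfrak f$ is diagonal in $j$. By the construction of $\mathcal S$, the function $\rho$ contains only the modes $|j|\ge2$.

It follows that $\kappa=-\langle(T+\Omega')\rho\rangle_\theta=O_*(\varepsilon^4)$. The self-induced part of $\mathsf C\rho$ sees only the modes $j=\pm1$, so it vanishes and $\mathsf C\rho=O_*(\varepsilon^2)$. Now set $w=h$ and normalize. Taylor's formula gives $PE=O_*(\varepsilon^4)$ and $\mathcal C=O_*(\varepsilon^2)$. ∎

### 8.3 Proof of Theorem 1.1

Apply Proposition 8.1 repeatedly, starting from $\mathfrak u_0$, with the widths $\sigma_0(\frac12+2^{-m-2})$, $m\ge0$. Let $\mathfrak u_m$ be the resulting states and put $\epsilon_m=\varepsilon^{-2}\mathfrak e(\mathfrak u_m)$. For a suitable constant $C$,
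$$\epsilon_0\le C\varepsilon,\qquad \epsilon_{m+1}\le C^{m+1}\epsilon_m^2,\qquad \|\mathfrak u_{m+1}-\mathfrak u_m\|\le C^{m+1}\epsilon_m.$$
By induction, $C^{m+2}\epsilon_m\le(C^3\varepsilon)^{2^m}$ and $\|\mathfrak u_m-\mathfrak u^0\|\lesssim\varepsilon$. The hypotheses of Proposition 8.1 therefore hold at every step, provided that $\varepsilon\le\varepsilon_0(\gamma)$.

At width $\sigma_0/2$, the states converge to a normalized state $\mathfrak u$ with $\mathfrak e=0$ and $\|\mathfrak u-\mathfrak u^0\|\le\varepsilon^{1/2}$. By Section 5.1 it defines a solution of (1.1). Properties (i) and (ii) follow from (5.1) and (5.2), with $p^\varepsilon=p$. The maximum point is unique because $\omega_*(s)<\omega_*(-\infty)$ for every $s$, by (2.4).

Finally, let $\gamma=\gamma(\varepsilon)\to0$ so slowly that $\varepsilon\le\varepsilon_0(\gamma)$. Then $r_n^2\to|\Gamma_n|/2\pi$ and $\operatorname{Re}Z=s+O(\varepsilon^{1/2})(1+|s|)$. We also have $|\omega_*'|\lesssim e^{\beta s}$ uniformly in $\gamma$, and $\omega_*(\log|X|)\to\bar\omega(X)$ uniformly. Together with (5.2), this proves (iii). ∎

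## 9 Leapfrogging and quasi-periodic dipoles

*Proof of Theorem 1.2.* (i) A leapfrogging orbit is the odd extension of a solution $p^0(\varpi t)+\mathtt U^0t$ of (1.2) in the half-plane, with $N=2$ and $d=1$. It is not a rigid translation. If $\partial_\varphi p^0$ belonged to $\mathcal T$ at some point, uniqueness for (1.2) would make it one. So (H1) holds.

The field $\mathcal F$ is homogeneous of degree $-1$. Hence
$$\mathcal Lp^0=\partial_\varpi p^0+\mathcal F(p^0)=2\varpi\,\partial_\varphi p^0+\mathtt U^0,$$
and (H2) holds with $q$ a multiple of $p^0$. We apply Theorem 1.1 and extend the solution by odd reflection.

(ii) and (iii). We use Kolmogorov's theorem [13, 18] in the following form. Let $H_0(I)$ be analytic, with Diophantine gradient $\varpi$ and invertible Hessian at $I=0$. Consider an analytic Hamiltonian sufficiently close to $H_0$ on a fixed complex neighbourhood of $\mathbb T^d\times\{0\}$. Then an analytic symplectic map close to the identity transforms it into
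$$\text{const}+\varpi\cdot I+\tfrac12I\cdot\mathsf Q(\varphi)I+O(|I|^3),\qquad\det\langle\mathsf Q\rangle_\varphi\ne0.$$

Take $N=d+1$, with $\Gamma_N=1$ and $\Gamma_1=\dots=\Gamma_d=\delta>0$. Let $\varpi$ be Diophantine with positive entries, which are necessarily distinct. We use as coordinates the centre of vorticity $z_c$ and the differences $\zeta_n=z_n-z_N$. The symplectic form splits into a part in $z_c$ and $\delta$ times a constant form in $\zeta$. A linear change of $\zeta$ that is $O(\delta)$-close to the identity makes the latter form standard.

In the plane, $z_c$ is conserved. In the half-plane, $L=\operatorname{Re}z_c$ is conserved and $\operatorname{Im}z_c$ is cyclic. Expand the contribution of the wall about $z_c$. Its linear terms vanish, and its remainder is $O(\delta L^{-2})$. Up to a constant, the reduced Hamiltonian divided by $\delta$ is therefore
$$\frac1{2\pi}\sum_{n=1}^d\log|\zeta_n|+O(\delta+L^{-2}),$$
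with $L=\infty$ in the plane. This holds on a complex neighbourhood of the collision-free torus $|\zeta_n|^2=1/(2\pi\varpi_n)$. The leading term has frequency $\varpi$ there, and its Hessian in the actions $|\zeta_n|^2/2$ is invertible. For $\delta$ small and $L$ large, Kolmogorov's theorem gives an embedded analytic invariant torus with frequency $\varpi$.

In the half-plane we recover $\operatorname{Im}z_c$ by applying $\partial_\varpi^{-1}$ to its velocity, whose average gives $\mathtt U^0$. This yields $p^0$ satisfying (H1). In Kolmogorov's coordinates, the reduced equation in (H2) is solved by
$$\hat I=\langle\mathsf Q\rangle_\varphi^{-1}v,\qquad\hat\varphi=\partial_\varpi^{-1}(\mathsf Q\hat I).$$
The vertical component is again obtained by applying $\partial_\varpi^{-1}$, with $\mathtt U'$ absorbing the average.

Theorem 1.1 now gives (iii) in the plane, and (ii) by odd reflection from the half-plane. The vorticity determines the maximum points of the cores. The cores are distinguished by their circulations and by their distances to the strong one. The map $\varphi\mapsto(p^\varepsilon_n-p^\varepsilon_N)_{n\le d}$ is an embedding, since it is $C^1$-close to one. Hence the vorticity, even modulo translations, determines $\varphi\in\mathbb T^d$, and all $d$ frequencies are present. ∎

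## References

[1] J. Bedrossian, M. Coti Zelati, V. Vicol, *Vortex axisymmetrization, inviscid damping, and vorticity depletion in the linearized 2D Euler equations*, Ann. PDE 5 (2019).

[2] M. Berti, P. Bolle, *A Nash–Moser approach to KAM theory*, Fields Inst. Commun. 75 (2015).

[3] M. Berti, Z. Hassainia, N. Masmoudi, *Time quasi-periodic vortex patches of Euler equation in the plane*, Invent. Math. 233 (2023).

[4] R. J. Briggs, J. D. Daugherty, R. H. Levy, *Role of Landau damping in crossed-field electron beams and inviscid shear flow*, Phys. Fluids 13 (1970).

[5] O. Bruno, P. Laurence, *Existence of three-dimensional toroidal MHD equilibria with nonconstant pressure*, Comm. Pure Appl. Math. 49 (1996).

[6] A. Castro, D. Córdoba, J. Gómez-Serrano, *Uniformly rotating smooth solutions for the incompressible 2D Euler equations*, Arch. Ration. Mech. Anal. 231 (2019).

[7] N. Crouseilles, E. Faou, *Quasi-periodic solutions of the 2D Euler equation*, Asymptot. Anal. 81 (2013).

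[8] J. Dávila, M. del Pino, M. Musso, S. Parmeshwar, *Global in time vortex configurations for the 2D Euler equations*, preprint (2023).

[9] J. Dávila, M. del Pino, M. Musso, J. Wei, *Gluing methods for vortex dynamics in Euler flows*, Arch. Ration. Mech. Anal. 235 (2020).

[10] A. Enciso, D. Peralta-Salas, F. Torres de Lizaur, *Quasi-periodic solutions to the incompressible Euler equations in dimensions two and higher*, J. Differential Equations 354 (2023).

[11] L. Franzoi, T. Hmidi, R. Montalto, *Time-periodic vortices near translating symmetric dipole patches*, arXiv:2607.07613.

[12] C. García, *Survey on periodic vortex patches*, arXiv:2607.12577.

[13] G. Benettin, L. Galgani, A. Giorgilli, J.-M. Strelcyn, *A proof of Kolmogorov's theorem on invariant tori using canonical transformations defined by the Lie method*, Nuovo Cimento B 79 (1984).

[14] H. Grad, *Toroidal containment of a plasma*, Phys. Fluids 10 (1967).

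[15] Z. Hassainia, T. Hmidi, N. Masmoudi, *Rigorous derivation of the leapfrogging motion for planar Euler equations*, Invent. Math. (2025), arXiv:2311.15765.

[16] Z. Hassainia, T. Hmidi, E. Roulley, *Desingularization of time-periodic vortex motion in bounded domains via KAM tools*, preprint (2024).

[17] K. M. Khanin, *Quasi-periodic motions of vortex systems*, Physica D 4 (1982).

[18] A. N. Kolmogorov, *On conservation of conditionally periodic motions for a small change in Hamilton's function*, Dokl. Akad. Nauk SSSR 98 (1954).

[19] B. F. Kraus, S. R. Hudson, *Theory and discretization of ideal magnetohydrodynamic equilibria with fractal pressure profiles*, arXiv:1709.10446.

[20] R. de la Llave, A. González, À. Jorba, J. Villanueva, *KAM theory without action-angle variables*, Nonlinearity 18 (2005).

[21] A. E. H. Love, *On the motion of paired vortices with a common axis*, Proc. London Math. Soc. 25 (1893).

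[22] C. Marchioro, M. Pulvirenti, *Vortices and localization in Euler flows*, Comm. Math. Phys. 154 (1993).

[23] D. Meyer, *Long time confinement of multiple concentrated vortices*, arXiv:2506.01477.
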